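# Large-data global regularity without symmetry for two-dimensional compressible Navier–Stokes flow with viscosity √ρ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the barotropic compressible Navier–Stokes equations on the two-dimensional torus, with shear viscosity proportional to $\sqrt\rho$ and zero bulk viscosity. If $\rho P'(\rho)$ lies between two positive constants, then every smooth initial state with positive density generates a unique global smooth solution, which converges exponentially to equilibrium. For a much wider class of pressures, including every $\gamma$-law, we obtain global strong solutions. No smallness, symmetry, capillarity or drag is assumed.

## 1. Introduction

On $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ consider

$$
\begin{aligned}
&\rho_t+\operatorname{div}(\rho u)=0,\\
&\rho(u_t+u\cdot\nabla u)+\nabla P(\rho)=\operatorname{div}\big(\mu(\rho)(\nabla u+\nabla u^T)\big)+\nabla\big(\lambda(\rho)\operatorname{div}u\big).
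\end{aligned}\tag{1.1}
$$

The most studied density-dependent viscosities satisfy the Bresch–Desjardins (BD) relation $\lambda=2(\rho\mu'-\mu)$ [1]. For $\mu=\nu\rho^\alpha$, the bulk viscosity $\mu+\lambda$ is then nonnegative exactly when $\alpha\ge1/2$. It has been an open problem whether a multidimensional system of this class has global regular solutions for all large data without symmetry.

### Previous results

The best known results for arbitrarily large data, with $P=\rho^\gamma$, are as follows.

* **Weak solutions.** Li and Xin [14] constructed global weak solutions in two dimensions for $\alpha>1/2$, $\gamma>1$ and $\gamma\ge2\alpha-1$. See also Vasseur–Yu [21] and Bresch–Vasseur–Yu [2].
* **Symmetric solutions.** Huang–Meng–Zhang [10] and Chen–Zhang–Zhu [3] proved global regularity for radial flows. Huang, Lei and Meng [8] recently treated rotationally symmetric flows with swirl in a disk, for $1/2<\alpha\le1$ and $\gamma>1$.
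* **Capillary fluids.** Global regularity without symmetry is known when a suitable Korteweg term is added [11].
* **Constant shear viscosity.** For $\mu$ constant and $\lambda=\rho^\beta$, Vaigant and Kazhikhov [20] proved global regularity in two dimensions when $\beta>3$. This was improved to $\beta>4/3$ by Huang–Li [9], to $\beta>1$ by Fan–Jiang–Li–Lü [5], and to $\beta=1$ by Fan–Huang–Lei and Li–Liang–Ye [6]. These results need a bulk viscosity that grows with the density.

### New results

We treat the endpoint $\alpha=1/2$:

$$
\mu(\rho)=\nu\sqrt\rho,\qquad \lambda(\rho)=-\nu\sqrt\rho,\qquad \nu>0. \tag{1.2}
$$

This is the only BD law that satisfies Stokes' hypothesis $\mu+\lambda=0$. It is also the kinetic law $\mu\propto\sqrt{\text{temperature}}$ along an isentrope of a planar monatomic gas, for which $\gamma=2$.

Throughout, $P\in C^\infty(0,\infty)$, $P'>0$, and $K(\rho)=\rho P'(\rho)$ is the bulk modulus. The initial data satisfy $\rho_0,u_0\in C^\infty(\mathbb T^2)$ and $\rho_0>0$, and are otherwise arbitrary. Put $\rho_*=\int\rho_0$ and $u_*=\rho_*^{-1}\int\rho_0u_0$.

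**Theorem 1 (global smooth solutions).** *Suppose that*

$$
0<K_-\le K(\rho)\le K_+<\infty\qquad\text{for all }\rho>0. \tag{A}
$$

*Then (1.1)–(1.2) has a unique solution $(\rho,u)\in C^\infty([0,\infty)\times\mathbb T^2)$ with $\rho>0$. There are $c,C>0$ such that, for all $t\geq0$,*

$$
C^{-1}\le\rho\le C,\qquad \|\rho(t)-\rho_*\|_{H^1\cap L^\infty}+\|u(t)-u_*\|_{W^{1,\infty}}\le Ce^{-ct}.
$$

Condition (A) holds for a fluid of constant compressibility, $P=K_0\log\rho$. It makes $P$ logarithmic in size as $\rho\to0$ and $\rho\to\infty$. It places no further restriction on $P$ in any prescribed compact range of densities.

**Theorem 2 (global strong solutions for general pressures).** *Suppose that, for some $\Lambda$,*

$$
|\log K(\rho)|\le\Lambda(1+|\log\rho|)\qquad\text{for all }\rho>0. \tag{B}
$$

*This includes $P=a\rho^\gamma$ for all $a,\gamma>0$. Then there is a global solution of (1.1)–(1.2) with the following properties.*

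1. *For all $1<r<2$ and $1\le s<\infty$,*
$$
\begin{gathered}
\log\rho\in L^\infty(0,\infty;H^1),\qquad \rho^{\pm1}\in L^\infty(0,\infty;L^s),\\
u\in L^\infty(0,\infty;W^{2,r}),\qquad \partial_t\log\rho,\ u_t\in L^\infty(0,\infty;L^2).
\end{gathered}
$$
*The equations hold almost everywhere.*
2. *As $t\to\infty$, $\rho\to\rho_*$ in $L^s$ and $u\to u_*$ in $W^{1,s}$, for every $s<\infty$.*
3. *The solution coincides with the smooth solution on the latter's maximal interval $[0,T^*)$. If $T^*<\infty$, then $\sup_{t<T^*}\|\log\rho(t)\|_\infty=\infty$.*

To my knowledge, these are the first global smooth or strong solutions of (1.1) in more than one dimension for arbitrary large data without symmetry, with a nonconstant shear viscosity. Even the weak existence theory of [14] excludes the law (1.2).

Under (B) alone, I do not prove pointwise density bounds, smoothness or uniqueness beyond $T^*$. The exponents $\alpha>1/2$ are not treated.

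### The method and its sources

Karafyllis and Krstic [13] stabilize a one-dimensional viscous gas between two pistons. They add the mechanical energy to the energy of an effective velocity, a transformation used by Shelukhin [18] and, in several dimensions, by Bresch and Desjardins [1]. Their key idea is to use this sum both as a Lyapunov functional and as a barrier. Its sublevel sets confine the density, and on those sets its dissipation controls the functional itself.

We use the same functional. For (1.2) it controls $\|\nabla\log\rho\|_{L^2}$, which just fails to confine the density in two dimensions. Three observations close the gap.

1. On a sublevel set, every power of $\rho$ is a Muckenhoupt weight with a uniform constant. Estimates of Hoff's type [7] can therefore be closed without pointwise density bounds.
2. Vorticity obstructs the $L^p$ estimates of the effective velocity used for radial flows, as noted in [8]. For $p=2+\varepsilon$, we show that the obstruction carries a factor $\varepsilon$. This uses an interpolation argument of Rochberg–Weiss [17] and Iwaniec–Sbordone [12].
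3. A symmetric trace-free planar stress solves a Cauchy–Riemann equation with constant coefficients. Bounding it in $L^\infty$ costs only a factor $\varepsilon^{-2/3}$.

The net error has size $\varepsilon^{1/3}$, and the pressure absorbs it.

## 2. The Lyapunov functional

By a Galilean transformation, a rescaling of density and time, and the addition of a constant to $P$, we may assume

$$
\nu=1,\qquad\int\rho=1,\qquad\int\rho u=0,\qquad P(1)=0.
$$

Conditions (A) and (B) are preserved, with new constants.

We use the classical local theory [16, 22]. There is a unique smooth solution with $\rho>0$ on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\|(\log\rho,u)(t)\|_{H^m}$ is unbounded for some $m$.

In Sections 2–4 we study this solution assuming only (B), which follows from (A). **Constants in these sections depend only on $\Lambda$, the initial data and the exponents displayed.** In particular, they do not depend on time.

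### Notation

Write $\dot f=f_t+u\cdot\nabla f$, $\langle f\rangle=\int_{\mathbb T^2}f$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Let $\Delta^{-1}f$ be the mean-zero solution of $\Delta\phi=f-\langle f\rangle$. Set

$$
\theta=\operatorname{div}u,\quad \omega=\partial_1u_2-\partial_2u_1,\quad \ell=\log\rho,\quad\mu=\rho^{1/2},\quad\eta=\rho^{-1/2},\quad b=-2\nabla\eta .
$$

Then

$$
\mu b=\nabla\ell,\qquad \rho b=2\nabla\mu,\qquad \nabla P=K\mu b,\qquad\rho|b|^2=|\nabla\ell|^2. \tag{2.1}
$$

Identify vectors in $\mathbb R^2$ with complex numbers, and put

$$
\partial_\pm=\partial_1\pm i\partial_2,\qquad q=\partial_+u,\qquad S=\mu q.
$$

The viscous stress is $\mu\mathbb E(u)$, where

$$
\mathbb E(u)=\nabla u+\nabla u^T-\theta I=\begin{pmatrix}\operatorname{Re}q&\operatorname{Im}q\\ \operatorname{Im}q&-\operatorname{Re}q\end{pmatrix}.
$$

The momentum equation therefore reads

$$
\rho\dot u+\nabla P=\partial_-S. \tag{2.2}
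$$

Let $Q(\rho)=\rho\int_1^\rho P(s)s^{-2}\,ds\ge0$, and define

$$
E=\int\Big(\tfrac12\rho|u|^2+Q\Big),\qquad V=E+\int\Big(\tfrac12\rho|u+b|^2+Q\Big).
$$

**Lemma 3 (BD identities).** *We have*

$$
\rho(\dot u+\dot b)+\nabla P=\nabla^\perp(\mu\omega), \tag{2.3}
$$

$$
E'=-\int\mu|q|^2,\qquad V'=-\mathcal D,\qquad \mathcal D:=\int\mu\big(|q|^2+\omega^2+K|b|^2\big). \tag{2.4}
$$

*Consequently,*

$$
\sup_{t<T^*}\|\nabla\ell\|_2^2\le4V(0),\qquad\int_0^{T^*}\mathcal D\,dt\le V(0). \tag{2.5}
$$

*Proof.* From $\dot\eta=\eta\theta/2$ we get $\dot b_i=-\partial_i(\eta\theta)-b_j\partial_iu_j$. Hence

$$
\rho\dot b_i=-\mu\partial_i\theta+\theta\partial_i\mu-2\partial_j\mu\,\partial_iu_j .
$$

The momentum equation is

$$
\rho\dot u_i+\partial_iP=\mu\Delta u_i+\partial_j\mu(\partial_ju_i+\partial_iu_j)-\theta\partial_i\mu .
$$

The two right sides add up to $\partial_j\big(\mu(\partial_ju_i-\partial_iu_j)\big)$, which proves (2.3).

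Since $\rho Q'-Q=P$, we have $\frac d{dt}\int Q=\int u\cdot\nabla P$. Test (2.2) with $u$ and (2.3) with $u+b$. Since $\operatorname{curl}(u+b)=\omega$, this gives (2.4). Finally, $|u|^2+|u+b|^2\ge|b|^2/2$ and (2.1) give (2.5). ∎

## 3. The density as a Muckenhoupt weight

Write $\langle f\rangle_I$ for the average over a square $I\subset\mathbb R^2$. We use three classical results.

* **Trudinger [19].** There are absolute constants $c_0,C_0>0$ such that, if $\|\nabla f\|_{L^2(I)}\le M$, then
$$\big\langle\exp(c_0|f-\langle f\rangle_I|^2/M^2)\big\rangle_I\le C_0.$$
* **Coifman–Fefferman [4].** If $1<r<\infty$ and $\sup_I\langle w^r\rangle_I^{1/r}\langle w^{-r'}\rangle_I^{1/r'}\le L$, then
$$\|w\nabla^2\phi\|_r\le C(r,L)\|w\Delta\phi\|_r\qquad\text{for }\phi\in C_c^\infty(\mathbb R^2).$$
* **Muckenhoupt–Wheeden [15].** If $\sup_I\langle w^4\rangle_I\langle w^{-4}\rangle_I\le L$, then on $\mathbb R^2$
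$$\|w\,(|x|^{-1}*f)\|_4\le C(L)\|wf\|_{4/3}.$$

**Lemma 4.** *For $s\in\mathbb R$, $1<r<\infty$, $t<T^*$ and $f\in C^1(\mathbb T^2;\mathbb C)$,*

$$
\int\rho^s+|\langle\ell\rangle|\le C, \tag{3.1}
$$

$$
\|\rho^s\nabla^2\Delta^{-1}f\|_r\le C\|\rho^sf\|_r,\qquad \|\rho^s\nabla f\|_r\le C\|\rho^s\partial_\pm f\|_r, \tag{3.2}
$$

$$
\|\rho^sf\|_4\le C\big(\|\rho^s\nabla f\|_{4/3}+\|f\|_1\big). \tag{3.3}
$$

*Proof.* By density we may take $f$ smooth. Extend all functions periodically. By (2.5) and Trudinger's inequality,

$$
\langle e^{s(\ell-\langle\ell\rangle_I)}\rangle_I\le C_s
$$

for every square of side at most $1$. Jensen's inequality gives $\langle\ell\rangle\le0$, while $1=\int e^\ell\le C_1e^{\langle\ell\rangle}$. This proves (3.1).

For larger squares, periodicity gives $\langle\rho^s\rangle_I\le4\int\rho^s$. Thus every square $I$ has a number $a_I>0$, equal to $e^{\langle\ell\rangle_I}$ or to $1$, such that

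$$
\langle\rho^s\rangle_I\le C_s\,a_I^s\qquad\text{for all }s\in\mathbb R.
$$

The powers of $a_I$ cancel in both weight conditions above. Hence $w=\rho^s$ satisfies them uniformly in time.

Fix $0\ne\chi\in C_c^\infty(\mathbb R^2)$ and apply the Coifman–Fefferman inequality to $\chi(x/R)\Delta^{-1}f$. Divide by $R^{2/r}$ and let $R\to\infty$. The terms containing derivatives of $\chi$ disappear, and we obtain on the torus

$$
\|\rho^s\nabla^2\Delta^{-1}f\|_r\le C\|\rho^s(f-\langle f\rangle)\|_r .
$$

By (3.1), $|\langle f\rangle|\le C\|\rho^sf\|_r$. This proves the first inequality in (3.2). The second follows from $\nabla f=\nabla\partial_\mp\Delta^{-1}\partial_\pm f$.

On the unit square $I$ we have $|f-\langle f\rangle|\le C|x|^{-1}*(|\nabla f|\mathbf 1_I)$. The Muckenhoupt–Wheeden inequality and (3.1) now give (3.3). ∎

We record three consequences.

**Uniformity in the exponent.** Put

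$$
\|f\|_{r,\mu}=\Big(\int\mu|f|^r\Big)^{1/r}.
$$

Since $s$ is arbitrary, (3.2) also holds in these norms. For fixed $s$, its constant can be chosen uniformly for $r\in[9/7,4]$. This follows by applying the Riesz–Thorin theorem to $\rho^s\nabla^2\Delta^{-1}\rho^{-s}$ with the measure $\mu\,dx$.

**Changing weights.** By (3.1) and Hölder's inequality, if $|w|\le Ce^{C|\ell|}$, then

$$
\|wf\|_{r_1}\le C\|f\|_{r_2}\qquad(1\le r_1<r_2\le\infty). \tag{3.4}
$$

By (B), this applies to $P$, to all powers of $\rho$ and $K$, and to their products.

**Gradients of density and pressure.** Since $\mathcal D\ge\int K\eta|\nabla\ell|^2$, (2.5) and (3.4) give

$$
\|\nabla\rho\|_r+\|\nabla P\|_r\le C\min(1,\mathcal D^{1/2})\qquad(1\le r<2). \tag{3.5}
$$

## 4. Velocity estimates without pointwise density bounds

Split the stress as

$$
S=F+\Pi,\qquad \Pi=\partial_+^2\Delta^{-1}P .
$$

By (2.2),

$$
\partial_-\Pi=\nabla P,\qquad\partial_-F=\rho\dot u,\qquad\langle\Pi\rangle=0. \tag{4.1}
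$$

Set

$$
A=\|q\|_{2,\mu},\qquad B=\|\sqrt\rho\,\dot u\|_2,\qquad H=A^2+\|\nabla P\|_{8/5}^2 .
$$

By (2.5), (3.2) and (3.5),

$$
\|\nabla u\|_{2,\mu}\le CA,\qquad H\le A^2+C,\qquad\int_0^{T^*}H\,dt\le C. \tag{4.2}
$$

**Lemma 5.** $\ \|\nabla u\|_{4,\mu}^2\le CH^{1/2}(B+H^{1/2})$.

*Proof.* Sobolev's inequality and (4.1) give $\|\Pi\|_8\le C\|\nabla P\|_{8/5}$. By (3.4),

$$
\|\eta\Pi\|_{2,\mu}+\|\eta\Pi\|_{4,\mu}\le CH^{1/2}.
$$

Thus $g=\eta F=q-\eta\Pi$ satisfies $\|g\|_{2,\mu}\le CH^{1/2}$. Also, (3.2) and (4.1) give $\|\eta\nabla F\|_2\le CB$.

Apply (3.3) to $|F|^2$ with the weight $\eta^{7/4}$:

$$
\|g\|_{8,\mu}^2=\big\|\eta^{7/4}|F|^2\big\|_4\le C\|\eta\nabla F\|_2\|\eta^{3/4}F\|_4+C\int\mu^2|g|^2 .
$$

Here $\|\eta^{3/4}F\|_4=\|g\|_{4,\mu}$ and $\int\mu^2|g|^2\le\|\mu\|_{4,\mu}\|g\|_{2,\mu}\|g\|_{4,\mu}$. By interpolation,

$$
\|g\|_{4,\mu}^3\le\|g\|_{2,\mu}\|g\|_{8,\mu}^2\le CH^{1/2}(B+H^{1/2})\|g\|_{4,\mu}.
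$$

The lemma follows because $\|\nabla u\|_{4,\mu}\le C\|g+\eta\Pi\|_{4,\mu}$. ∎

**Proposition 6.** *There is $\delta_0\in(0,1]$, depending only on $\Lambda$ and the data, such that for $1<r<2$,*

$$
\sup_{t<T^*}\Big(B+\int\rho|\dot u|^{2+\delta_0}+\|F\|_\infty+\|u\|_{W^{2,r}}\Big)+\int_0^{T^*}\|\dot u\|_8^2\,dt\le C. \tag{4.3}
$$

*Proof.* Let $\Gamma=\eta(|P|+K)$. By (3.4), $\Gamma$ is bounded in every $L^s$ with $s<\infty$.

**Step 1: the bound on $A$.** Testing (2.2) with $\dot u$ gives

$$
B^2=-\operatorname{Re}\int\mu\bar q\,\partial_+\dot u+\int P\operatorname{div}\dot u .
$$

We have $\partial_+\dot u=\dot q+O(|\nabla u|^2)$ and $\operatorname{div}\dot u=\dot\theta+O(|\nabla u|^2)$. Also $\dot\mu=-\mu\theta/2$, $\dot P=-K\theta$, and $\frac d{dt}\int f=\int(\dot f+\theta f)$. Therefore

$$
\frac d{dt}\Big(\frac12A^2-\int P\theta\Big)+B^2\le C\int\mu(|\nabla u|+\Gamma)|\nabla u|^2 .
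$$

By Hölder's inequality and Lemma 5, the right side is at most

$$
\begin{aligned}
CA\big(\|\nabla u\|_{4,\mu}^2+\|\nabla u\|_{4,\mu}\big)
&\le CH(B+H^{1/2})+CH^{3/4}(B+H^{1/2})^{1/2}\\
&\le\tfrac12B^2+CH(1+H).
\end{aligned}
$$

Moreover, $|\int P\theta|\le\|\eta P\|_{2,\mu}\|\theta\|_{2,\mu}\le CA$. For a large constant $C'$, the function

$$
Y=\tfrac12A^2-\int P\theta+C'
$$

therefore satisfies $Y\ge1+A^2/4$ and $Y'+\frac12B^2\le CHY$. Gronwall's inequality and (4.2) yield

$$
\sup_{t<T^*}H+\int_0^{T^*}B^2\,dt\le C. \tag{4.4}
$$

In particular, $\|S\|_1\le A\le C\min(1,\mathcal D^{1/2})$. We estimate $\nabla S$ by (2.2), (3.2), (3.4) and (3.5), and then use Sobolev's inequality and $q=\eta S$. For $1<r<2$ and $1<s<\infty$ this gives

$$
\|S\|_{W^{1,r}}+\|S\|_s+\|\nabla u\|_s\le C\big(B+\min(1,\mathcal D^{1/2})\big). \tag{4.5}
$$

**Step 2: an inequality for the acceleration.** Let $v=\dot u$ and $\Sigma=\mu\mathbb E(u)-PI$, so that $\rho v=\operatorname{div}\Sigma$. Applying $\partial_t+\operatorname{div}(u\,\cdot)$ gives

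$$
\rho\dot v_i=\partial_j\big(\dot\Sigma_{ij}+\theta\Sigma_{ij}-\Sigma_{ik}\partial_ku_j\big).
$$

Hence

$$
\rho\dot v=\partial_-(\mu\partial_+v)+\operatorname{div}R,\qquad|R|\le C\mu(|\nabla u|+\Gamma)|\nabla u|. \tag{4.6}
$$

For $0\le\delta\le1$, put $I_\delta=\int\mu|v|^\delta|\nabla v|^2$. The function $y=|v|^{\delta/2}v$ is $C^1$ and satisfies

$$
|\nabla y|\ge|v|^{\delta/2}|\nabla v|,\qquad|\partial_+y|\le|v|^{\delta/2}\big(|\partial_+v|+C\delta|\nabla v|\big).
$$

By (3.2),

$$
I_\delta\le C\int\mu|v|^\delta|\partial_+v|^2+C\delta^2I_\delta .
$$

Consequently there is $\delta_0\in(0,1]$ such that, for $0\le\delta\le\delta_0$,

$$
\operatorname{Re}\int\mu\,\partial_+v\,\overline{\partial_+(|v|^\delta v)}\ \ge\ \int\mu|v|^\delta|\partial_+v|^2-C\delta I_\delta\ \ge\ cI_\delta .
$$

Testing (4.6) with $|v|^\delta v$ and using Young's inequality, we obtain

$$
\frac d{dt}\int\rho|v|^{2+\delta}+cI_\delta\le C\int\mu(|\nabla u|+\Gamma)^2|\nabla u|^2|v|^\delta . \tag{4.7}
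$$

**Step 3: the case $\delta=0$.** By Lemma 5 and (4.4), the right side of (4.7) is at most

$$
C\big(\|\nabla u\|_{4,\mu}^4+\|\nabla u\|_{4,\mu}^2\big)\le C(B^2+H),
$$

whose time integral is bounded. Thus $B\le C$ and $\int_0^{T^*}I_0\,dt\le C$. Since

$$
\|v\|_8\le C(\|\nabla v\|_{8/5}+\|v\|_1)\le C(I_0^{1/2}+B),
$$

the integral bound in (4.3) follows. The left side of (4.5) is now bounded uniformly in time.

**Step 4: the case $\delta=\delta_0$.** We have $\||v|^{\delta_0}\|_{3/2}\le1+\|v\|_{3/2}\le C$. By (3.4) and (4.5), the right side of (4.7) is at most

$$
C\big\|\mu(|\nabla u|+\Gamma)^2\big\|_6\,\|\nabla u\|_{12}^2\le C(B^2+\mathcal D).
$$

Its time integral is bounded, so $\int\rho|v|^{2+\delta_0}\le C$.

By (3.4), $\|\partial_-F\|_{2+\delta_0/2}\le C$. Also $|\langle F\rangle|=|\langle S\rangle|\le C$. Thus (3.2) and Morrey's inequality give $\|F\|_\infty\le C$.

Finally,

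$$
\partial_jq=\eta\,\partial_jS-\tfrac12b_jS. \tag{4.8}
$$

By (2.5), (3.4) and (4.5), this is bounded in $L^r$ for every $r<2$. By (3.2), so is $\nabla^2u$. The mean of $u$ is controlled by

$$
\langle u\rangle=-\int\rho\,(u-\langle u\rangle). \tag{4.9}
$$

This completes the proof. ∎

## 5. The barrier for the density

The next lemma is the key cancellation.

**Lemma 7.** *Let $0<\varepsilon\le1/4$ and $p=2+\varepsilon$. For every smooth real function $\psi$ on $\mathbb T^2$,*

$$
\Big|\int\mu|b|^\varepsilon b\cdot\nabla^\perp\psi\Big|\le C\varepsilon\,\|b\|_{p,\mu}^{p-1}\|\nabla\psi\|_{p,\mu},
$$

*where $C$ is independent of $\varepsilon$ and $t$.*

*Proof.* In this proof, vectors are elements of $\mathbb C^2$ with the bilinear dot product. Let $\xi=\nabla^\perp\psi$. We may assume that $b$ and $\xi$ are nonzero. Multiplying them by positive constants, we may also assume $\|b\|_{p,\mu}=\|\xi\|_{p,\mu}=1$. The field $\mu b$ remains a gradient.

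Let $\mathbb P=I-\nabla\Delta^{-1}\operatorname{div}$ be the Leray projection, and define

$$
\Phi(z)=\int\mu\,|b|^zb\cdot\mathbb P\big(|\xi|^{\varepsilon-z}\xi\big).
$$

The fields $|b|^zb$ and $|\xi|^{\varepsilon-z}\xi$ are set to zero where $b$ and $\xi$, respectively, vanish. For $|z|<1$ they depend holomorphically on $z$ with values in $L^2$. Hence $\Phi$ is holomorphic there.

For $|z|\le1/2$, the exponents

$$
r=\frac p{1+\varepsilon-\operatorname{Re}z},\qquad r'=\frac p{1+\operatorname{Re}z}
$$

are conjugate, and $r\in[9/7,4]$. Moreover,

$$
\big\||b|^zb\big\|_{r',\mu}=\big\||\xi|^{\varepsilon-z}\xi\big\|_{r,\mu}=1 .
$$

By Section 3, $\mathbb P$ is bounded on $L^r(\mu\,dx)$ uniformly in this range of $r$. Thus $|\Phi(z)|\le C$ for $|z|\le1/2$.

We have $\Phi(0)=0$, because $\mu b$ is a gradient and the range of $\mathbb P$ is divergence free. The Schwarz lemma gives $|\Phi(\varepsilon)|\le2C\varepsilon$. Since $\mathbb P\xi=\xi$, the number $\Phi(\varepsilon)$ is the integral to be estimated. ∎

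**Proposition 8.** *Assume (A). There is $p_0>2$ such that*

$$
\sup_{t<T^*}\big(\|\ell\|_{W^{1,p_0}}+\|u\|_{W^{2,p_0}}\big)<\infty. \tag{5.1}
$$

*Proof.* Let $0<\varepsilon\le1/4$ and $p=2+\varepsilon$. Constants may now depend on $K_\pm$. Until $\varepsilon$ is chosen, they do not depend on $\varepsilon$. Put

$$
X=\int\rho|b|^p=\int\rho^{-\varepsilon/2}|\nabla\ell|^p,\qquad Z=\int\mu|b|^p .
$$

**Step 1: the evolution of $X$.** Multiply (2.3) by $|b|^\varepsilon b$ and integrate. Since $b\cdot\nabla^\perp\mu=0$,

$$
\frac1pX'+\int K\mu|b|^p=\int\mu|b|^\varepsilon b\cdot\nabla^\perp\omega-\int\mu|b|^\varepsilon b\cdot(\mu\dot u). \tag{5.2}
$$

By (2.1) and (2.2), $\eta\,\partial_-S=\mu\dot u+Kb$. Apply (3.2), uniformly in $p$, first to $\partial_ju$ and then to $S$. With (4.8), this gives

$$
\begin{aligned}
\|\nabla\omega\|_{p,\mu}\le C\|\nabla q\|_{p,\mu}
&\le C\|\eta\,\partial_-S\|_{p,\mu}+C\|S\|_\infty Z^{1/p}\\
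&\le C\|\mu\dot u\|_{p,\mu}+C(1+\|S\|_\infty)Z^{1/p}.
\end{aligned}
$$

Insert this and Lemma 7 into (5.2). Using $K\ge K_-$ and Young's inequality, we get

$$
X'+cZ\le C\varepsilon(1+\|S\|_\infty)Z+C\|\mu\dot u\|_{p,\mu}^p. \tag{5.3}
$$

By Proposition 6 and (3.4),

$$
\|\mu\dot u\|_{p,\mu}^p=\int(\mu|\dot u|)^\varepsilon\mu^3|\dot u|^2\le(1+B)\big\|\mu^3|\dot u|^2\big\|_2\le C\|\dot u\|_8^2. \tag{5.4}
$$

**Step 2: the size of the stress.** Let $\sigma=2+\varepsilon/2$. Hölder's inequality gives

$$
\int|\nabla\ell|^\sigma\le X^{\sigma/p}\Big(\int\rho^\sigma\Big)^{1-\sigma/p}.
$$

Since $\int\rho^\sigma\le1+\int\rho^3\le C$, we have $\|\nabla\ell\|_\sigma\le C(1+X)$.

For any smooth periodic $f$ we can write $f-\langle f\rangle=k*\partial_-f$, where $k$ is the kernel of $\partial_+\Delta^{-1}$. It satisfies $|k(x)|\le C/|x|$ on $[-\frac12,\frac12]^2$. Since $2-\sigma'\ge\varepsilon/4$ and $1/\sigma'\le2/3$,

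$$
\|k\|_{\sigma'}\le C\varepsilon^{-2/3}.
$$

By (4.1) and (A), $|\partial_-\Pi|\le K_+|\nabla\ell|$. Together with Proposition 6, this yields

$$
\|S\|_\infty\le\|F\|_\infty+\|\Pi\|_\infty\le C\varepsilon^{-2/3}(1+X). \tag{5.5}
$$

**Step 3: the choice of $\varepsilon$.** Combining (5.3)–(5.5), we find

$$
X'+\big(c-C_1\varepsilon^{1/3}(1+X)\big)Z\le C_1\|\dot u\|_8^2, \tag{5.6}
$$

where $c$ and $C_1$ are independent of $\varepsilon$ and $t$. The number

$$
X_*=1+\int\rho_0\big(1+|b(0)|^3\big)+C_1\int_0^{T^*}\|\dot u\|_8^2\,dt
$$

is finite by Proposition 6, and it does not depend on $\varepsilon$.

Now fix $\varepsilon\in(0,1/4]$ with $C_1\varepsilon^{1/3}(1+X_*)\le c$. We have $X(0)\le X_*-1$. On any interval $[0,t]$ where $X\le X_*$, integrating (5.6) gives $X\le X_*-1$. By continuity, $X\le X_*$ on all of $[0,T^*)$.

It follows from Step 2 and (3.1) that $\ell$ is bounded in $W^{1,\sigma}$, hence in $L^\infty$, and that $S$ is bounded. Take $p_0=\min(\sigma,2+\delta_0)$. Then $\partial_-S=\rho\dot u+\nabla P$ is bounded in $L^{p_0}$. By (3.2) and (4.8), so is $\nabla^2u$. This proves (5.1). ∎

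## 6. Proof of Theorem 1

**Global smoothness.** By Proposition 8, the functions $\ell$, $u$ and $\nabla u$ are bounded on $[0,T^*)\times\mathbb T^2$. Write the system as

$$
\begin{aligned}
\ell_t+u\cdot\nabla\ell&=-\operatorname{div}u,\\
u_t+u\cdot\nabla u+\nabla h(\ell)&=\operatorname{div}(\eta\nabla u)+\mathcal B(\nabla\eta,\nabla u).
\end{aligned}\tag{6.1}
$$

Here $h'(\ell)=P'(e^\ell)$, and $\mathcal B$ is bilinear with constant coefficients.

Fix $m\ge2$ and set

$$
N^2=\|\nabla^m\ell\|_2^2+\|\nabla^mu\|_2^2,\qquad U=\|\nabla^{m+1}u\|_2 .
$$

We use the Gagliardo–Nirenberg inequality

$$
\|\nabla^jf\|_{2m/j}\le C\|f\|_\infty^{1-j/m}\|\nabla^mf\|_2^{j/m}\qquad(0\le j\le m).
$$

With the chain rule, it gives $\|\nabla^m\eta\|_2+\|\nabla^mh(\ell)\|_2\le CN$. Apply it also to $\nabla u$ and to $f\in\{\ell,\eta,u\}$. For $1\le j\le m$ and any $\kappa>0$,

$$
\big\||\nabla^jf|\,|\nabla^{m+1-j}u|\big\|_2\le CN^{j/m}U^{1-j/m}\le\kappa U+C_\kappa N. \tag{6.2}
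$$

Apply $\nabla^m$ to (6.1) and test with $(\nabla^m\ell,\nabla^mu)$. Integrate by parts once in the pressure, diffusion and $\mathcal B$ terms. Each of

$$
[\nabla^m,u\cdot\nabla]\ell,\qquad[\nabla^m,u\cdot\nabla]u,\qquad[\nabla^m,\eta]\nabla u,\qquad\nabla^{m-1}\mathcal B(\nabla\eta,\nabla u)
$$

is a sum of products covered by (6.2). Since $\eta$ is bounded below,

$$
(N^2)'+cU^2\le C(U+N)(\kappa U+C_\kappa N).
$$

Taking $\kappa$ small gives $(N^2)'\le C_mN^2$. Every Sobolev norm is therefore bounded on bounded time intervals, and $T^*=\infty$. Uniqueness is part of the local theory.

**Exponential convergence.** The density stays in a compact subset of $(0,\infty)$, so we can conclude as in [13]. We have $Q(\rho)\le C(\rho-1)^2$ and $\int\rho=1$. Poincaré's inequality, (4.9) and (4.2) give

$$
V\le C\big(\|\nabla u\|_2^2+\|\nabla\rho\|_2^2\big)\le C\mathcal D .
$$

By (2.4), $V$ decays exponentially. Hence so does $\|\rho-1\|_{H^1}+\|u\|_2$. Interpolating with (5.1), where $p_0>2$, gives exponential decay of $\|\rho-1\|_\infty+\|u\|_{W^{1,\infty}}$. ∎

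## 7. Proof of Theorem 2

**Approximation.** Choose smooth functions $\chi_n:\mathbb R\to\mathbb R$ with $\chi_n(s)=s$ for $|s|\le n$ and $|\chi_n(s)|\le\min(|s|,n+1)$ for all $s$. Define

$$
K_n(\rho)=K\big(e^{\chi_n(\log\rho)}\big),\qquad P_n(\rho)=\int_1^\rho\frac{K_n(s)}s\,ds .
$$

Then $P_n=P$ on $[e^{-n},e^n]$. Each $P_n$ satisfies (A), and all of them satisfy (B) with the same $\Lambda$.

Let $(\rho_n,u_n)$ be the global smooth solution given by Theorem 1 for the pressure $P_n$ and the data $(\rho_0,u_0)$. The estimates of Sections 2–4 hold uniformly in $n$ and $t$. They give all the spatial bounds in assertion 1.

They also bound

$$
\partial_t\ell_n=-u_n\cdot\nabla\ell_n-\operatorname{div}u_n,\qquad\partial_tu_n=\dot u_n-u_n\cdot\nabla u_n
$$

in $L^\infty(0,\infty;L^2)$. Here $\|\dot u_n\|_2\le C$ follows from (4.3) and (3.4).

**Passage to the limit.** By the Rellich and Arzelà–Ascoli theorems, a subsequence satisfies

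$$
\ell_n\to\ell\ \text{ in }C([0,T];L^s),\qquad u_n\to u\ \text{ in }C([0,T];W^{1,s})
$$

for all finite $T$ and $s$. We may also assume $\ell_n\to\ell$ almost everywhere. Put $\rho=e^\ell$. The limit attains the initial data and inherits the uniform bounds.

For $a\in\mathbb R$,

$$
|\rho_n^a-\rho^a|\le|a|(\rho_n^a+\rho^a)|\ell_n-\ell| .
$$

By (3.1), every power of $\rho_n$ therefore converges in $C([0,T];L^s)$. At almost every point, $|\ell_n|\le n$ for large $n$, so $P_n(\rho_n)\to P(\rho)$ almost everywhere. This sequence is bounded in every $L^s((0,T)\times\mathbb T^2)$, so it converges in each of these spaces.

Thus $(\rho,u)$ solves the conservative form of (1.1)–(1.2) in distributions. By the bounds in assertion 1, every term in (1.1) belongs to $L^\infty(0,\infty;L^r)$ for $r<2$, and the equations hold almost everywhere. This proves assertion 1.

**Convergence to equilibrium.** We work with the approximations and omit the index $n$. Since $Q(1)=Q'(1)=0$ and $Q''=K/\rho^2$, condition (B) gives

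$$
C^{-1}e^{-(\Lambda+2)|\ell|}(\rho-1)^2\le Q(\rho)\le Ce^{(\Lambda+2)|\ell|}(\rho-1)^2 .
$$

By (3.4), Sobolev's inequality, (4.9), (4.2) and (3.5),

$$
c\big(\|\rho-1\|_1^2+\|u\|_1^2\big)\le E\le C\big(\|\rho-1\|_8^2+\|u\|_8^2\big)\le C\big(\|\nabla\rho\|_{8/5}^2+\|\nabla u\|_{8/5}^2\big)\le C\mathcal D .
$$

Since $E$ is nonincreasing, $tE(t)\le C\int_0^t\mathcal D\le C$. Hence

$$
\|\rho(t)-1\|_1+\|u(t)\|_1\le Ct^{-1/2},
$$

uniformly in $n$. This bound passes to the limit. Interpolating it with assertion 1 proves assertion 2.

**Comparison with the smooth solution.** Let $T<T^*$. For large $n$, the density of the smooth solution lies in $[e^{-n},e^n]$ on $[0,T]$. That solution then solves the system with pressure $P_n$, and by uniqueness it equals $(\rho_n,u_n)$ on $[0,T]$. It therefore equals the limit.

Suppose that $T^*<\infty$ and that $\log\rho$ is bounded on $[0,T^*)\times\mathbb T^2$. Then a single $n$ works on the whole interval. Since $(\rho_n,u_n)$ is smooth with positive density on $[0,T^*]$, all Sobolev norms of $(\log\rho,u)$ remain bounded. This contradicts the maximality of $T^*$ and proves assertion 3. ∎
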